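# A uniform bound for the characters of $p$-adic groups and their covers

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1 Background and history

Throughout, $F$ is a finite extension of $\mathbb Q_p$, with ring of integers $\mathfrak O$, uniformizer $\varpi$ and residue field of order $q$. Let $G$ be the group of $F$-points of a connected reductive group, $\mathfrak g$ its Lie algebra, and $d$ the number of positive roots over $\bar F$. The character $\Theta_\pi$ of an irreducible smooth representation $\pi$ is a function on the regular semisimple set. Its size is measured against the discriminant $D(\gamma)=\det(1-\mathrm{Ad}\,\gamma\mid\mathfrak g/\mathfrak g_\gamma)$.

**Theorem 1.1** (Harish-Chandra [HC99]). *For each $\pi$, the function $|D|^{1/2}\Theta_\pi$ is locally bounded on $G$.*

This bound depends on $\pi$, because it comes from local expansions whose range of validity shrinks as the depth of $\pi$ grows. For $\mathrm{SL}_2$ with $p$ odd, the formulas of Sally and Shalika [SS] give a bound independent of $\pi$. No such formulas are available in general.

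Kim, Shin and Templier [KST16, KST20] studied the dependence on $\pi$ in connection with families of automorphic forms. They conjectured that, for fixed regular $\gamma$,
$$\Theta_\pi(\gamma)/\deg(\pi)\longrightarrow0$$
as $\pi$ runs over supercuspidal representations with unitary central character and the formal degree $\deg(\pi)$ tends to infinity. They proved this for Yu's tame supercuspidals under further hypotheses. The strongest general result known to us is conditional.

**Theorem 1.2** (Szumowicz [Sz]). *Let $G$ be semisimple, and assume that all its irreducible supercuspidal representations are compactly induced from open compact subgroups. Then, for each fixed regular $\gamma$, the values $\Theta_\pi(\gamma)$ are bounded as $\pi$ runs over these representations.*

A related problem is to make Bernstein's uniform admissibility theorem [Be] sharp. That theorem bounds $\dim\pi^{K_n}$ independently of $\pi$, where $K_n$ is a congruence subgroup of level $n$. The optimal growth in $n$ has been studied for $\mathrm{GL}_N$ in [MS, DGM].

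### 1.2 The problem and the results

We show that the bound in Theorem 1.1 does not depend on $\pi$. We allow a topological central extension
$$1\to\mu_r\to\tilde G\to G\to1,$$
the linear case being $r=1$. Representations of $\tilde G$ are assumed genuine. There is no condition on $p$ or $r$, and no construction of supercuspidal representations is used.

**Theorem 1.3.** *There is a constant $C$, depending only on $\tilde G$, such that*
$$|D(\gamma)|^{1/2}\,|\Theta_\pi(\gamma)|\le C$$
*for every irreducible representation $\pi$ with unitary central character and every regular semisimple $\gamma\in\tilde G$ that is compact modulo the center.*

**Theorem 1.4.**

1. *If $r=1$, there is a constant $C$ such that $|D(\gamma)|^{1/2}|\Theta_\pi(\gamma)|\le C$ for all irreducible tempered $\pi$ and all regular semisimple $\gamma$. In particular, the conjecture of Kim, Shin and Templier holds for all discrete series.*
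2. *Let $\Lambda$ be a small lattice in $\mathfrak g$ (see §2.2), and let $K_n=\exp(\varpi^n\Lambda)$. There is a constant $C$ such that $\dim\pi^{K_n}\le Cq^{nd}$ for all irreducible $\pi$ and all $n\ge0$.*
3. *If $G$ is quasi-split, the dimensions of the spaces of Whittaker functionals of irreducible representations of $\tilde G$ are bounded.*

For quasi-split $G$, principal series show that the exponents $1/2$ and $d$ cannot be improved. For $\mathrm{GL}_N$, the bound of [DGM] also takes the Gelfand–Kirillov dimension into account; we do not recover that refinement.

### 1.3 Strategy of the proof

We use the method behind the Mœglin–Waldspurger theorem [MW, Va], in the form given for covers by Patel [Pa, Chapter 4]. There, a nilpotent element defines characters of small compact subgroups. Their multiplicities in $\pi$ are values of the Fourier transform of $\Theta_\pi$ on lattice cosets. Different scales are compared by averaging and conjugating by a cocharacter.

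We attach such characters to every $Y\in\mathfrak g$ (§3), and then argue in three steps.

- Averaging and conjugation preserve positivity. So an inequality between invariant distributions that holds on cosets near Cartan subalgebras holds on all cosets (§4).
- Near Cartan subalgebras the multiplicities are bounded independently of $\pi$. This follows from a divisibility property of formal degrees (§5).
- The resulting majorization survives rescaling and descent to centralizers. Induction on the dimension then gives the pointwise bound (§6).

Several ingredients are classical. The nilpotent step in §4 is the one in Howe's finiteness theorem [Ho74, HC99]. The lattices of §3 and the intertwining argument are modelled on Howe's Kirillov theory [Ho77]. Semisimple descent is due to Harish-Chandra, and the link between formal degrees and constant terms to Harish-Chandra and Rogawski [HC99, Ro].

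### 1.4 A question

Our constants come from compactness arguments and depend on $F$.

**Question 1.5.** For $r=1$ and $p$ large, can the constant in Theorem 1.3 be bounded in terms of the absolute root datum alone?

## 2. Preliminaries

### 2.1 Lattices, weights and distributions

Fix a character $\psi$ of $F$ that is trivial on $\mathfrak O$ but not on $\varpi^{-1}\mathfrak O$. Fix a nondegenerate invariant symmetric form $\langle\ ,\ \rangle$ on $\mathfrak g$. Lattices are $\mathfrak O$-lattices of full rank, and $L^\perp=\{H:\langle H,L\rangle\subset\mathfrak O\}$. We write $gX$ for $\mathrm{Ad}(g)X$, and $X=X_{\mathfrak z}+X_{\rm der}$ according to $\mathfrak g=\mathfrak z\oplus\mathfrak g_{\rm der}$.

Constants implied by $\ll$ and $\asymp$ may depend on the groups, Cartan subalgebras and lattices that have been fixed. They never depend on a representation, a distribution, a weight, or the variable $Y$.

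Let $D(X)$ be the discriminant on $\mathfrak g$. Put
$$w(X)=\prod_i\max(1,|x_i|)^{1/2},$$
where the $x_i\in\bar F$ are the eigenvalues of $\mathrm{ad}\,X$. Thus $|D|^{1/2}\le w$.

A *weight* is a measurable $G$-invariant function $\phi\ge0$ on $\mathfrak g$ for which
$$\mathrm{mass}(\phi)=\sum_{\mathfrak t}\int_{\mathfrak t}\phi$$
is finite. The sum runs over fixed representatives of the finitely many conjugacy classes of Cartan subalgebras. Put $\mu_\phi=\phi\,|D|^{-1/2}dX$.

Harish-Chandra proved that the normalized orbital integrals of a test function are bounded [HC70; Ko, §17]. By Weyl's integration formula it follows that, for each fixed compact set $E$,
$$\mu_\phi(E)\ll\mathrm{mass}(\phi).\tag{2.1}$$

Let $G^r$ be the open subgroup of $G$ generated by the $r$-th powers. We call a distribution $T$ on $\mathfrak g$ *invariant* if it is fixed by $G^r$, and we write $T(E)$ for $T(1_E)$. Define
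$$\|T\|_L=\inf\{\mathrm{mass}(\phi):\ |T(Y+L)|\le\mu_\phi(Y+L)\text{ for all }Y\in\mathfrak g\}\in[0,\infty].$$
This quantity does not increase when $L$ is enlarged.

The Fourier transform of a locally integrable function $\theta$ is the distribution given by
$$\hat\theta(Y+L)=\operatorname*{avg}_{H\in L^\perp}\theta(H)\,\psi(-\langle Y,H\rangle).$$

### 2.2 Covering groups and characters

We use the following standard facts. For covers, see [Li, Theorems 4.1.10 and 4.3.2], [BJ] and [Pa, §4.3].

(a) There is a $G$-stable open and closed neighbourhood $U$ of $0$, with an equivariant map $\exp:U\to\tilde G$. This map is a homeomorphism onto an open and closed set of compact elements. It obeys the Campbell–Hausdorff formula near $0$.

(b) The character $\Theta_\pi$ is locally integrable, and locally constant on the regular set. Put $\theta_\pi=\Theta_\pi\circ\exp$ on $U$, and $\theta_\pi=0$ elsewhere. Near $0$,
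$$\theta_\pi=\sum_{\mathcal O}c_{\mathcal O}(\pi)\,\hat\mu_{\mathcal O},$$
where $\mathcal O$ runs over the nilpotent orbits. Here $\hat\mu_0=1$ and $\hat\mu_{\mathcal O}(\varpi^2H)=q^{\dim\mathcal O}\hat\mu_{\mathcal O}(H)$.

(c) Every irreducible representation embeds in one that is parabolically induced from an irreducible supercuspidal representation. Supercuspidal matrix coefficients have compact support modulo the center.

Call a lattice $\Lambda\subset U$ *small* if $[\Lambda,\Lambda]\subset p^2\Lambda$ and $\exp\Lambda$ is a subgroup of $\tilde G$, governed by the Campbell–Hausdorff formula, whose image lies in $G^r$. Every lattice has a small multiple. For small $\Lambda$, the exponential map preserves Haar measure, and $[\Lambda,\Lambda^\perp]\subset p^2\Lambda^\perp$.

### 2.3 Cells

Fix a norm on $\mathfrak z$, and let $R\ge1$. We say that $X$ and $X'$ lie in the same *$R$-cell* if $|X_{\mathfrak z}-X'_{\mathfrak z}|\le R$ and the eigenvalues of $\mathrm{ad}\,X$ and $\mathrm{ad}\,X'$ can be matched to within $R$. This is an equivalence relation. Its classes are open, closed and $G$-stable.

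**Lemma 2.1.** *Let $\mathfrak t$ be a Cartan subalgebra, and let $L\subset B$ be lattices.*

1. *If $R$ is large, then $Y+B$ lies in the $R$-cell of $Y$, for every $Y\in\mathfrak t$.*
2. *Fix $R$. On each cell $w$ varies by a bounded factor. The indicator function of a cell has bounded mass. A cell meets a bounded number of the cosets $Y+L\subset\mathfrak t+B$.*

*Proof.* Diagonalize $\mathrm{ad}\,\mathfrak t$ over $\bar F$. Choose $R\in|\bar F^\times|$ strictly larger than the absolute values of all entries of $\mathrm{ad}\,b$, for $b\in B$. Let $y_i$ be the eigenvalues of $\mathrm{ad}\,Y$.

On any disc $|z-y|\le R$, the polynomial $\det(z-\mathrm{ad}\,Y)$ has Gauss norm $\prod_i\max(R,|y-y_i|)$. Its difference with $\det(z-\mathrm{ad}(Y+b))$ has strictly smaller norm. So the two polynomials have equally many zeros in the disc. Enlarging $R$ to account for the center gives (1).

The claim about $w$ is clear. On the intersection of a cell with a Cartan subalgebra, each root takes values in at most $\dim\mathfrak g$ discs of radius $R$. This intersection is therefore covered by a bounded number of balls of bounded radius. Together with (1), this gives (2). ∎

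### 2.4 Restriction to a subalgebra

Let $M\subset G$ be the group of points of a connected reductive subgroup containing a maximal torus. Write $\mathfrak g=\mathfrak m\oplus\mathfrak s$ orthogonally, and put
$$\Delta(X)=\det(\mathrm{ad}\,X\mid\mathfrak s),\qquad\mathfrak m^\circ=\{X\in\mathfrak m:\Delta(X)\ne0\}.$$

The conjugation map $G^r\times\mathfrak m^\circ\to\mathfrak g$ is a submersion. Hence an invariant distribution $T$, regarded as a generalized function, has an $M^r$-invariant restriction $T_M$ to $\mathfrak m^\circ$. For locally integrable functions this is the usual restriction. A weight $\phi$ restricts to a weight on $\mathfrak m$ of mass $\ll\mathrm{mass}(\phi)$.

A lattice is *adapted* if it has the form $L=L_{\mathfrak m}\oplus L_{\mathfrak s}$.

**Lemma 2.2.** *Let $L$ be adapted and let $Q\subset\mathfrak m^\circ$ be compact. If $\tau\in F$ has large absolute value, then for all $X\in\tau Q$ and all invariant $T$,*
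$$T(X+L)=\mathrm{vol}(L_{\mathfrak s})\,T_M(X+L_{\mathfrak m}).$$

*Proof.* For $u\in L_{\mathfrak s}$, let $A(u)\in\mathfrak s$ solve $[A(u),X]=u$. Then $|A(u)|\ll|u|/|\tau|$. For $v\in L_{\mathfrak m}$,
$$\exp(A(u))(X+v)=X+u+v+E(u,v),$$
where $E$ vanishes at $0$ and has Lipschitz constant $O(|\tau|^{-1})$. So this map is a measure-preserving bijection from $L$ onto $X+L$. It pulls $T$ back to $T_M(X+v)$. ∎

**Lemma 2.3.** *For a Cartan subalgebra $\mathfrak t$ and lattices $L\subset B$,*
$$\sum_{Y\in(\mathfrak t+B)/L}w(Y)\,\mu_\phi(Y+L)\ll\mathrm{mass}(\phi).$$

By Lemma 2.1, the choice of representatives changes such a sum by a bounded factor only.

*Proof.* It suffices to prove that
$$\mu_\phi(Y+B)\ll w(Y)^{-1}\,\mathrm{mass}(\phi)\qquad(Y\in\mathfrak t).\tag{2.2}$$
Indeed, we may then apply (2.2) to the restriction of $\phi$ to each cell, and sum using Lemma 2.1.

We prove (2.2) by induction on $\dim G$. Translating $\phi$ by a central element, we may assume $Y\in\mathfrak g_{\rm der}$. For bounded $Y$, use (2.1).

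For the remaining $Y$, we use compactness of the unit sphere of $\mathfrak t\cap\mathfrak g_{\rm der}$. We may suppose $Y\in\tau Q$, where $|\tau|$ is large and $Q\subset\mathfrak t$ is a small compact neighbourhood of a point $Y_0$ of that sphere. Let $M\ne G$ be the centralizer of $Y_0$, and enlarge $B$ to an adapted lattice.

On $Y+B_{\mathfrak m}$ we have $|\Delta|\asymp|\tau|^{\dim\mathfrak s}$. Also $w(Y)\asymp|\tau|^{\dim\mathfrak s/2}w_M(Y)$. Since $|D|=|\Delta|\,|D_M|$ on $\mathfrak m$, Lemma 2.2 and (2.2) for $M$ give the claim. ∎

## 3. Lattices $L_Y$ and characters $\chi_Y$

Let $\Lambda$ be small, and put $K=\exp\Lambda$ and $L=\tau\Lambda^\perp$, where $\tau\in F^\times$. For $Y\in\mathfrak g$ define
$$\Lambda_j=\{A\in\Lambda:[A,Y]\in\varpi^{-2j}L\},\qquad\mathfrak a_Y=\sum_{j\ge0}\varpi^j\Lambda_j,$$
$$L_Y=L+[\mathfrak a_Y,Y],\qquad\iota(Y)=[L_Y:L].$$
These objects depend only on the coset $Y+L$.

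**Lemma 3.1.**

1. *We have $[\mathfrak a_Y,\mathfrak a_Y]\subset p^2\mathfrak a_Y$ and $\langle Y,[\mathfrak a_Y,\mathfrak a_Y]\rangle\subset\tau\mathfrak O$. Moreover, $\tau^{-1}\mathfrak a_Y\subset L_Y^\perp\subset(\tau\varpi)^{-1}\mathfrak a_Y$.*
2. *All cosets of $L$ in $Y+L_Y$ are conjugate under $K$.*
3. *The index $\iota(Y)$ is a power of $q$, and $\iota(Y)^2$ divides the cardinality of the $K$-orbit of $Y+L$.*
4. *We have $w(Y)\ll\iota(Y)$ on $\mathfrak g$. On each set $\mathfrak t+B$ we have $\iota(Y)\ll w(Y)$.*

*Proof.* Choose a basis $e_i$ of $\Lambda$ that puts the alternating form $\tau^{-1}\langle Y,[A,A']\rangle$ in normal form, and let $e_i^*$ be the dual basis. Each $e_i$ pairs nontrivially with at most one other basis vector. Define $m_i\ge0$ so that $q^{m_i}$ is the larger of $1$ and the absolute value of this pairing. Then
$$\Lambda_j=\bigoplus_i\varpi^{\max(0,m_i-2j)}\mathfrak Oe_i,\qquad\mathfrak a_Y=\bigoplus_i\varpi^{\lceil m_i/2\rceil}\mathfrak Oe_i,\qquad L_Y=\tau\bigoplus_i\varpi^{-\lfloor m_i/2\rfloor}\mathfrak Oe_i^*.$$
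These formulas give the last two assertions of (1). The first follows from the Jacobi identity, which gives $[\Lambda_i,\Lambda_j]\subset p^2\Lambda_{\max(i,j)}$.

For (2), we first check that $[\mathfrak a_Y,L_Y]\subset p^2L_Y$. Let $A\in\varpi^i\Lambda_i$ and $A'\in\varpi^j\Lambda_j$. If $i\ge j$, then $[A,[A',Y]]\in p^2L$. If $i<j$, use the identity
$$[A,[A',Y]]=[[A,A'],Y]+[A',[A,Y]].$$

Now let $Y'\in Y+L+[A,Y]$, with $A\in p^k\mathfrak a_Y$. The exponential series shows that
$$\exp(-A)Y'\in Y+L+p^{k+1}[\mathfrak a_Y,Y].$$
After finitely many such steps we reach $Y+L$. This proves (2).

For $A\in\Lambda$, the operator $e^{\mathrm{ad}A}-1$ is $\mathrm{ad}\,A$ followed by an automorphism of $L$. So the stabilizer of $Y+L$ in $K$ is $\exp\Lambda_0$, which has index $\prod q^{m_i}$. Since $\iota(Y)=\prod q^{\lfloor m_i/2\rfloor}$, we obtain (3).

Finally, the theory of elementary divisors gives
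$$\iota(Y)^2\asymp\max_{j\ge0}\|\wedge^j\mathrm{ad}\,Y\|,\qquad\text{whereas}\qquad w(Y)^2=\max_{j\ge0}|\mathrm{tr}\wedge^j\mathrm{ad}\,Y|.$$
Thus $w\ll\iota$. The two maxima are comparable on $\mathfrak t$, where $\mathrm{ad}\,Y$ is diagonal in a fixed basis. Adding an element of $B$ changes the first by a bounded factor, as one sees by expanding minors. It changes the second by a bounded factor, by Lemma 2.1. ∎

Suppose now that $|\tau|$ is large. By (1) and the Campbell–Hausdorff formula, $K_Y=\exp(L_Y^\perp)$ is a group, and
$$\chi_Y(\exp H)=\psi(\langle Y,H\rangle)$$
is a character of it. The required size of $|\tau|$ does not depend on $Y$. This includes the case $p=2$, since $\langle Y,[L_Y^\perp,L_Y^\perp]\rangle\subset\tau^{-1}\varpi^{-2}\mathfrak O$ absorbs the denominators.

For $\pi$ of finite length, let $e_Y$ be the projection onto the $\chi_Y$-isotypic subspace, and let $m_\pi(Y)$ be its rank. Taking the trace of $e_Y$ and using (2), we get
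$$m_\pi(Y)=\hat\theta_\pi(Y+L_Y)=\iota(Y)\,\hat\theta_\pi(Y+L).\tag{3.1}$$

**Lemma 3.2.** *If $\pi$ is irreducible and $m_\pi(Y)$ and $m_\pi(Y')$ are nonzero, then $Y+L$ meets a $G$-conjugate of $Y'+L$.*

*Proof.* By irreducibility, $e_Y\pi(g)e_{Y'}\ne0$ for some $g$. Then $\chi_Y$ and the $g$-conjugate of $\chi_{Y'}$ agree on $\exp(L_Y^\perp\cap gL_{Y'}^\perp)$. Hence $Y-gY'\in L_Y+gL_{Y'}$. So $Y+L_Y$ meets $g(Y'+L_{Y'})$, and Lemma 3.1(2) applies. ∎

## 4. A positivity theorem for invariant distributions

**Proposition 4.1.** *For every lattice $L$ there are lattices $L'\subset L\subset B$ and a finite set $\mathcal T$ of Cartan subalgebras with the following property. If $T$ is invariant and*
$$T(Y+L')\ge0\qquad\text{for all }Y\in\mathfrak t+B,\ \mathfrak t\in\mathcal T,\tag{4.1}$$
*then $T(Y+L)\ge0$ for all $Y\in\mathfrak g$.*

*Proof.* We use induction on $\dim G$, the case of a torus being trivial.

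We are free to shrink $L$. So assume $L=L_{\mathfrak z}\oplus L_{\rm der}$, where $L_{\rm der}$ is a multiple of the Lie algebra of a special parahoric group scheme of the derived group. Then $L$ is stable under a special parahoric subgroup $K_0$. It is also graded by a maximal split torus whose apartment contains the special vertex. Give $\mathfrak g_{\rm der}$ the norm with unit ball $L_{\rm der}$.

Condition (4.1) is preserved when $T$ is translated by a central element. We may therefore take $Y\in\mathfrak g_{\rm der}$, and argue by a second induction on $|Y|$, for all $T$ at once.

Let $Y_0$ be a point of the unit sphere of $\mathfrak g_{\rm der}$. We shall find a neighbourhood $V$ of $Y_0$ for which the inductive step can be made whenever $Y\in\tau V$ and $|\tau|$ is large. Finitely many such neighbourhoods cover the sphere, and we combine the finitely many requirements on $L'$, $B$ and $\mathcal T$. The remaining $Y$ form a bounded set, and we enlarge $B$ to contain it.

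*Case 1: $Y_0$ is nilpotent.* An $\mathfrak{sl}_2$-triple gives a cocharacter whose weight filtration satisfies
$$Y_0\in\mathfrak g_{\ge2},\qquad\mathfrak g_{\ge1}\subset[\mathfrak g,Y_0].$$
By the Iwasawa decomposition, the same filtration is defined by a $K_0$-conjugate $\lambda$ of a cocharacter of our split torus. Thus $L$ is graded by $\lambda$. Put $a=\lambda(\varpi^r)\in G^r$ and
$$L_1=L+a^{-1}L=L+(a^{-1}L\cap\mathfrak g_{\ge1}).$$

For $E\in a^{-1}L\cap\mathfrak g_{\ge1}$, choose $A$ with $[A,\tau Y_0]=E$ and $|A|\ll|\tau|^{-1}$. Let $Y\in\tau V$. If $V$ is small and $|\tau|$ is large, then $\exp A$ lies in $G^r$, stabilizes $L$, and satisfies
$$\exp(A)Y\in Y+E+L.$$
So $T$ takes the same value on all cosets of $L$ in $Y+L_1$. Hence
$$T(Y+L)=[L_1:L]^{-1}\,T(aY+aL_1).$$

The lattice $aL_1$ contains $L$, and $|aY_0|<1$. For $V$ small and $|\tau|$ large, $aY+aL_1$ is therefore a union of cosets $Y'+L$ with $|Y'_{\rm der}|<|Y|$. The second induction gives $T(Y+L)\ge0$.

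*Case 2: $Y_0$ is not nilpotent.* Let $M\ne G$ be the centralizer of the semisimple part of $Y_0$. Then $Y_0\in\mathfrak m^\circ$. Choose an adapted lattice $L_{\mathfrak m}\oplus L_{\mathfrak s}\subset L$. The proposition for $(M,L_{\mathfrak m})$ provides $L'_{\mathfrak m}$, $B_{\mathfrak m}$ and $\mathcal T_M$. We require
$$L'\subset L'_{\mathfrak m}\oplus L_{\mathfrak s},\qquad B\supset B_{\mathfrak m}\oplus L_{\mathfrak s},\qquad\mathcal T\supset\mathcal T_M.$$

Let $\Omega$ be the set of $X$ in the $1$-cell of $Y_0$ in $\mathfrak m$ that satisfy $|\Delta(X)|=|\Delta(Y_0)|$. It is an $M$-stable open and closed subset of $\mathfrak m$, contained in $\mathfrak m^\circ$. So $T'=1_{\tau\Omega}T_M$ is an invariant distribution on $\mathfrak m$. We claim that it satisfies (4.1) for $M$ when $|\tau|$ is large.

Cosets that miss $\tau\Omega$ contribute zero. So let $X\in(\mathfrak t+B_{\mathfrak m})\cap\tau\Omega$, with $\mathfrak t\in\mathcal T_M$. The eigenvalues and the central part of $X$ are $O(|\tau|)$. Lemma 2.1(1) then gives $|X|\ll|\tau|$. Thus $\tau^{-1}X$ lies in a fixed compact subset of $\Omega$. For large $|\tau|$ it follows that $X+L'_{\mathfrak m}\subset\tau\Omega$, and Lemma 2.2 gives
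$$\mathrm{vol}(L_{\mathfrak s})\,T'(X+L'_{\mathfrak m})=T(X+L'_{\mathfrak m}+L_{\mathfrak s})\ge0.$$
This proves the claim. Hence $T'(X+L_{\mathfrak m})\ge0$ for all $X\in\mathfrak m$.

Choose a compact open neighbourhood $Q\subset\Omega$ of $Y_0$, and a compact open subgroup $K'\subset G^r$ stabilizing $L_{\mathfrak m}\oplus L_{\mathfrak s}$. Then $V=K'Q$ is a compact open neighbourhood of $Y_0$ in $\mathfrak g$. By Lemma 2.2 and $K'$-invariance, $T$ is nonnegative on the cosets of $L_{\mathfrak m}\oplus L_{\mathfrak s}$ centred in $\tau V$. For large $|\tau|$ and $Y\in\tau V$, the set $Y+L$ is a union of such cosets. ∎

**Corollary 4.2.** *For every lattice $L$ there are lattices $L^+,B\supset L$ and a finite set $\mathcal T$ of Cartan subalgebras such that, for all invariant $T$,*
$$\|T\|_{L^+}\ll\sum_{\mathfrak t\in\mathcal T}\ \sum_{Y\in(\mathfrak t+B)/L}w(Y)\,|T(Y+L)|.$$

*Proof.* Proposition 4.1 remains true when its three lattices are multiplied by the same scalar. So we may choose $L^+$, $B$ and $\mathcal T$ such that nonnegativity on the $L$-cosets in the sets $\mathfrak t+B$ implies nonnegativity on all $L^+$-cosets.

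Assume that the sum is finite. Take $R$ so large that each of these cosets $Y+L$ lies in a single $R$-cell $c(Y)$, and set
$$\phi=C_0\sum_{\mathfrak t}\sum_Yw(Y)\,|T(Y+L)|\,1_{c(Y)}.$$
Its mass is bounded by a constant times the sum in the statement.

On $Y+L$ we have $|D|^{-1/2}\ge w^{-1}\gg w(Y)^{-1}$. Thus, for a suitable constant $C_0$, we have $\mu_\phi(Y+L)\ge|T(Y+L)|$ on each of these cosets. Now apply the positivity property to $\mu_\phi-\mathrm{Re}(\zeta T)$, for every $\zeta\in\mathbb C$ with $|\zeta|=1$. ∎

## 5. Multiplicities and formal degrees

**Proposition 5.1.** *There is a lattice $L$ such that $\|\hat\theta_\pi\|_L\ll1$ for all irreducible representations $\pi$ of $\tilde G$.*

### 5.1 Supercuspidal representations

Choose a discrete, torsion-free, cocompact subgroup $\Gamma$ of the center of $\tilde G$, lying over the split center of $G$. An unramified twist does not change $\theta_\pi$. So we may assume that the supercuspidal representation $\pi$ is trivial on $\Gamma$. It is then unitary, and its coefficients have compact support on $\tilde G/\Gamma$. Let $\deg(\pi)$ be its formal degree for a fixed Haar measure on that group.

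Fix $L=\tau\Lambda^\perp$ as in (3.1), and put
$$\iota_\pi=\min\{\iota(Y):m_\pi(Y)\ne0\}.$$

**Lemma 5.2.** *We have $\deg(\pi)\gg\iota_\pi$.*

*Proof.* For $n\ge0$ put $s_n=\hat\theta_\pi(\varpi^{-2n}L)$. Divide the cosets of $L$ in $\varpi^{-2n}L$ into $K$-orbits. By (3.1), the orbit of $Y+L$ contributes its cardinality times $m_\pi(Y)/\iota(Y)$. By Lemma 3.1(3), this contribution is an integer multiple of $\iota(Y)$. Since the indices are powers of $q$, we conclude that $s_n\in\iota_\pi\mathbb Z$.

For large $n$, the local character expansion gives
$$s_n=c_0(\pi)+\sum_{j=1}^da_jq^{2nj}.$$
Let $S$ be the shift $n\mapsto n+1$. Applying $\prod_{j=1}^d(S-q^{2j})$, we find
$$c_0(\pi)\prod_{j=1}^d(1-q^{2j})\in\iota_\pi\mathbb Z.\tag{5.1}$$

It remains to show that $c_0(\pi)=\kappa\deg(\pi)$, with $\kappa\ne0$ independent of $\pi$. We recall Harish-Chandra's argument, which also applies to $\tilde G$. Fix a regular elliptic $H\in\mathfrak g$, and put $\gamma_n=\exp(\varpi^{2n}H)$. Let $f(g)=(\pi(g)v,v)$ for a unit vector $v$. Schur orthogonality gives
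$$\Theta_\pi(\gamma_n)=\deg(\pi)\int_{\tilde G/\Gamma}f(g\gamma_ng^{-1})\,dg.$$

Up to a fixed volume factor, the integral is an orbital integral of the test function $1_U\cdot(f\circ\exp)$ on $\mathfrak g$. By the Shalika germ expansion, it is a polynomial in $q^{2n}$ for large $n$. Its constant term is $\kappa f(1)=\kappa$, where $\kappa$ is a fixed nonzero multiple of the germ of the zero orbit at $H$. That germ is nonzero at regular elliptic elements, by Rogawski's theorem [Ro].

The left side is also a polynomial in $q^{2n}$, with constant term $c_0(\pi)$. Thus $c_0(\pi)=\kappa\deg(\pi)\ne0$, and (5.1) proves the lemma. ∎

*Proof of Proposition 5.1 for supercuspidal $\pi$.* Take $L^+$, $B$ and $\mathcal T$ from Corollary 4.2. Let $Y\in\mathfrak t+B$, with $\mathfrak t\in\mathcal T$ and $m_\pi(Y)\ne0$.

Choose $Y_0$ with $m_\pi(Y_0)\ne0$ and $\iota(Y_0)=\iota_\pi$. By Lemma 3.2, we may change $Y$ and $Y_0$ within their cosets so that they are conjugate. Lemma 3.1(4) then gives
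$$\iota(Y)\ll w(Y)=w(Y_0)\ll\iota_\pi.$$

Take an orthonormal basis of the $\chi_Y$-isotypic space. The corresponding diagonal matrix coefficients, multiplied by $\deg(\pi)^{1/2}$, are orthonormal in $L^2(\tilde G/\Gamma)$. Apply Bessel's inequality to the function $\mathrm{vol}(K_Y)^{-1}\chi_Y$, extended by zero. This gives
$$m_\pi(Y)\deg(\pi)\le\mathrm{vol}(K_Y)^{-1}\ll\iota(Y).$$
Lemma 5.2 now shows that $m_\pi(Y)\ll1$. By (3.1) and Lemma 3.1(4), it follows that $w(Y)\,\hat\theta_\pi(Y+L)\ll1$.

By Lemmas 3.2 and 2.1(1), all the cosets in the sets $\mathfrak t+B$ on which $\hat\theta_\pi$ is nonzero lie in one $R$-cell, with $R$ independent of $\pi$. By Lemma 2.1(2), their number is bounded. Corollary 4.2 therefore gives $\|\hat\theta_\pi\|_{L^+}\ll1$. ∎

### 5.2 Arbitrary representations

Embed $\pi$ in $I=\mathrm{Ind}_{\tilde P}^{\tilde G}\sigma$, where $P=MN$ is one of the finitely many standard parabolic subgroups and $\sigma$ is an irreducible supercuspidal representation of $\tilde M$. By §5.1 there is a lattice $L_0\subset\mathfrak m$, independent of $\sigma$, and a weight $\phi_0$ of bounded mass, such that $\mu_{\phi_0}$ majorizes $|\hat\theta_\sigma|$ on the cosets of $L_0$.

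Choose a compact open subgroup $K_0$ with $G=PK_0$. For a test function $f$ on $\mathfrak g$, put
$$f_P(X)=\int_{K_0}\int_{\mathfrak n}f(k(X+Z))\,dZ\,dk\qquad(X\in\mathfrak m).$$
With suitable measures, the following standard statements hold ([vD] and [Ko, §13]).

- We have $\theta_I(f)=\theta_\sigma(f_P)$ for $f$ supported in a fixed small neighbourhood of $0$. The computation of the induced trace is the same on a cover.
- The map $f\mapsto f_P$ commutes with the Fourier transform.
- At a $G$-regular element of $\mathfrak m$, the normalized orbital integrals of $f$ and $f_P$ agree.

Take $L=\tau\Lambda^\perp$ with $|\tau|$ so large that (3.1) holds, that $L^\perp$ lies in the neighbourhood above, and that $kL_0\subset L$ for all $k\in K_0$. If $f=1_{Y+L}$, then $f_P$ is nonnegative and invariant under translation by $L_0$. Since $m_\pi(Y)\le m_I(Y)$, we obtain
$$0\le\hat\theta_\pi(f)\le\hat\theta_I(f)=\hat\theta_\sigma(f_P)\le\mu_{\phi_0}(f_P).$$

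For regular $X\in\mathfrak g$, let $\phi(X)$ be the sum of the values of $\phi_0$ at those $G$-conjugates of $X$ that lie in the chosen Cartan subalgebras of $\mathfrak m$. Put $\phi=0$ elsewhere. Then $\mathrm{mass}(\phi)\ll\mathrm{mass}(\phi_0)$. The third statement and Weyl's formula give $\mu_{\phi_0}(f_P)\ll\mu_\phi(f)$. Hence $\|\hat\theta_\pi\|_L\ll1$, which completes the proof of Proposition 5.1. ∎

## 6. The main theorem

### 6.1 Descent to a centralizer

Call a function on $\mathfrak g$ *admissible* if it is $G^r$-invariant, locally integrable, and locally constant on the regular set. We treat two situations together. In each, a lattice $L_1\subset\mathfrak g$ is fixed.

**(i)** The function $\theta$ is admissible, $H_0\in L_1^\perp$ is semisimple, and $M$ is the centralizer of $H_0$. Put
$$\theta^\sharp(Z)=\theta(H_0+Z),\qquad\delta A=[A,H_0].$$

**(ii)** We have $\theta=\theta_\pi$, where $\pi$ is irreducible with unitary central character. The element $\gamma_0\in\tilde G$ is semisimple and compact modulo the center, and $M$ is the connected centralizer of its image in $G$. Put
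$$\theta^\sharp(Z)=\Theta_\pi(\gamma_0\exp Z),\qquad\delta=\mathrm{Ad}(\gamma_0^{-1})-1.$$

In both cases $\delta$ is invertible on $\mathfrak s$, and it commutes with $\mathrm{ad}\,Y$ for $Y\in\mathfrak m$.

Fix a sufficiently small $M$-stable open and closed neighbourhood $U_M$ of $0$ in $\mathfrak m$. Let $\theta_M$ equal $\theta^\sharp$ on $U_M$ and vanish elsewhere. By submersivity, $\theta_M$ is admissible on $\mathfrak m$. In case (ii), its $M^r$-invariance holds because $r$-th powers in $\tilde M$ commute with $\gamma_0$.

**Proposition 6.1.** *There is a lattice $L^+\subset\mathfrak m$, independent of $\theta$, such that $\|\hat\theta_M\|_{L^+}\ll\|\hat\theta\|_{L_1}$.*

*Proof.* Let $\phi$ be a weight such that $\mu_\phi$ majorizes $|\hat\theta|$ on the cosets of $L_1$. Choose a small adapted lattice $\Lambda$ for which $\Lambda_{\mathfrak m}$ is small for $M$. Put $L=\tau\Lambda^\perp$. We take $|\tau|$ large; in particular, $L\supset L_1$ and $L^\perp\cap\mathfrak m\subset U_M$. All conditions on $\tau$ will be independent of $Y$ and $\theta$.

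Let $Y\in\mathfrak m$. Since $\mathrm{ad}\,Y$ preserves $\mathfrak m$ and $\mathfrak s$, the lattices $\mathfrak a_Y$, $L_Y$ and $\mathfrak c=L_Y^\perp$ are adapted. Their $\mathfrak m$-components are the lattices attached to $Y$ in the group $M$.

Choose $c\ge0$ such that $\varpi^c\delta^{-1}$ preserves $\Lambda_{\mathfrak s}$ and $L_{\mathfrak s}$. This $c$ does not depend on $\tau$. Since $\delta$ commutes with $\mathrm{ad}\,Y$, the operator $\varpi^c\delta^{-1}$ also preserves $\mathfrak a_Y\cap\mathfrak s$.

For $u\in\mathfrak c_{\mathfrak s}$ and $H\in\mathfrak c_{\mathfrak m}$, put $A=\delta^{-1}u$. In the two cases, define $\Phi(u,H)$ by
$$H_0+\Phi(u,H)=\mathrm{Ad}(\exp A)(H_0+H),$$
$$\gamma_0\exp\Phi(u,H)=\exp(A)\,\gamma_0\exp(H)\exp(-A).$$
Then $\theta^\sharp(\Phi(u,H))=\theta_M(H)$. Moreover,
$$\Phi(u,H)=u+H+E(u,H),$$
where $E$ is a convergent series of brackets of length at least two in $A$, $u$ and $H$. These three elements lie in $\tau^{-1}\varpi^{-c-1}\mathfrak a_Y$.

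By Lemma 3.1(1), $E$ has Lipschitz constant $O(|\tau|^{-1})$ for the norm with unit ball $\mathfrak c$, and $|\langle Y,E\rangle|=O(|\tau|^{-1})$. Both estimates are uniform in $Y$ and $\tau$. For large $|\tau|$, the map $\Phi$ is therefore a measure-preserving bijection of $\mathfrak c$. Since $\langle Y,u\rangle=0$, it satisfies $\psi(\langle Y,\Phi(u,H)\rangle)=\psi(\langle Y,H\rangle)$. Hence
$$\hat\theta_M\bigl(Y+(L_Y\cap\mathfrak m)\bigr)=\operatorname*{avg}_{Z\in\mathfrak c}\theta^\sharp(Z)\,\psi(-\langle Y,Z\rangle).\tag{6.1}$$

We claim that the right side has absolute value at most $\mu_\phi(Y+L_Y)$. In case (i), it equals
$$\sum_{Y'\in(Y+L_Y)/L_1}\hat\theta(Y'+L_1)\,\psi(\langle Y',H_0\rangle),$$
and the claim follows.

In case (ii), it equals $\mathrm{tr}(\pi(\gamma_0)e_Y)$. The element $\gamma_0$ lies in a fixed open subgroup that is compact modulo the center, and this subgroup contains $K_Y$ when $|\tau|$ is large. It preserves an inner product on $\pi$, since the central character is unitary. Thus
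$$|\mathrm{tr}(\pi(\gamma_0)e_Y)|\le m_\pi(Y)=\hat\theta(Y+L_Y)\le\mu_\phi(Y+L_Y).$$

Now fix $\tau$. Applying Lemma 3.1(2) in both $M$ and $G$ gives
$$\iota_M(Y)\,|\hat\theta_M(Y+L_{\mathfrak m})|\le\iota(Y)\,\mu_\phi(Y+L).$$
Take $L^+$, $B_{\mathfrak m}$ and $\mathcal T$ from Corollary 4.2 for $(M,L_{\mathfrak m})$. Each member of $\mathcal T$ is also a Cartan subalgebra of $\mathfrak g$. By Lemma 3.1(4) and Lemma 2.3,
$$\|\hat\theta_M\|_{L^+}\ll\sum_{\mathfrak t\in\mathcal T}\ \sum_{Y\in(\mathfrak t+B_{\mathfrak m})/L_{\mathfrak m}}w(Y)\,\mu_\phi(Y+L)\ll\mathrm{mass}(\phi).\qquad∎$$

### 6.2 The bound on the Lie algebra

**Proposition 6.2.** *Let $\mathfrak t$ be a Cartan subalgebra and $L$ a lattice. There is a neighbourhood $\omega$ of $0$ in $\mathfrak t$ such that*
$$|D(H)|^{1/2}\,|\theta(H)|\ll\|\hat\theta\|_L$$
*for all admissible $\theta$ and all regular $H\in\omega$.*

*Proof.* Enlarging $L$, we may assume $L=L_{\mathfrak z}\oplus L_{\rm der}$. We take $\omega=\mathfrak t\cap L^\perp$ and use induction on $\dim G$.

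If $G$ is a torus, the numbers $\hat\theta(Y+L)$ are the Fourier coefficients of $\theta$ on $L^\perp$. The sum of their absolute values is $\ll\|\hat\theta\|_L$, and the bound follows.

Otherwise, consider the compact set
$$\omega_0=\{H\in\omega:H_{\rm der}\notin\varpi L^\perp\}.$$
The centralizer $M$ of a point $H_0\in\omega_0$ is a proper subgroup. For small $H\in\mathfrak t$ we have $|D(H_0+H)|=|\Delta(H_0)|\,|D_M(H)|$. Proposition 6.1(i) and the inductive hypothesis therefore give the bound on a neighbourhood of $H_0$ that is independent of $\theta$. By compactness, the bound holds on $\omega_0$.

For $k\ge0$, put $\sigma_k(X)=X_{\mathfrak z}+\varpi^kX_{\rm der}$ and $\theta_k=\theta\circ\sigma_k$. Then
$$\hat\theta_k(Y+L)=\hat\theta(\sigma_k^{-1}(Y+L)),$$
and the set on the right is a union of cosets of $L$. So if $\phi$ majorizes $\hat\theta$, then $\hat\theta_k$ is majorized by the weight
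$$q^{k(\dim\mathfrak g_{\rm der}-d)}\,\phi\circ\sigma_k^{-1}.$$
A Cartan subalgebra of $\mathfrak g_{\rm der}$ has dimension $\dim\mathfrak g_{\rm der}-2d$, so this weight has mass $q^{kd}\,\mathrm{mass}(\phi)$. Hence $\|\hat\theta_k\|_L\le q^{kd}\|\hat\theta\|_L$.

Every regular element of $\omega$ has the form $\sigma_kH$ with $H\in\omega_0$ and $k\ge0$. For such an element,
$$|D(\sigma_kH)|^{1/2}\,|\theta(\sigma_kH)|=q^{-kd}\,|D(H)|^{1/2}\,|\theta_k(H)|\ll\|\hat\theta\|_L.\qquad∎$$

### 6.3 Proof of Theorem 1.3

There are finitely many conjugacy classes of maximal tori. So we may assume that $\gamma$ lies over a fixed one, with Lie algebra $\mathfrak t$. The elements over this torus that are compact modulo the center form a set that is itself compact modulo the center of $\tilde G$. Since $|\Theta_\pi|$ is invariant under that center, it suffices to prove the bound near each point $\gamma_0$ of this set, on a neighbourhood independent of $\pi$.

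Let $M$ and $\theta_M$ be as in case (ii) of §6.1, with $L_1$ the lattice of Proposition 5.1. Propositions 5.1 and 6.1 give $\|\hat\theta_M\|_{L^+}\ll1$. Proposition 6.2, applied to $M$, then gives
$$|D_M(H)|^{1/2}\,|\Theta_\pi(\gamma_0\exp H)|\ll1$$
for regular $H$ in a fixed neighbourhood of $0$ in $\mathfrak t$. After shrinking this neighbourhood, $|D(\gamma_0\exp H)|$ is a constant multiple of $|D_M(H)|$. The theorem follows. ∎

## 7. Consequences of the main theorem

We now prove the three parts of Theorem 1.4.

### 7.1 Tempered characters

Let $r=1$, let $\pi$ be tempered, and let $\gamma$ be regular semisimple. Let $P=MN$ be the parabolic subgroup attached to $\gamma$: the eigenvalues of $\mathrm{Ad}\,\gamma$ have absolute value $1$ on $\mathfrak m$ and less than $1$ on $\mathfrak n$. Then $\gamma$ is compact modulo the center of $M$. Casselman's theorem [Ca] gives
$$|D(\gamma)|^{1/2}\,\Theta_\pi(\gamma)=|D_M(\gamma)|^{1/2}\,\Theta_{r_P\pi}(\gamma),$$
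where $r_P\pi$ is the normalized Jacquet module.

By the geometric lemma, the length of $r_P\pi$ is bounded in terms of $G$. Write each constituent as $\sigma\otimes\chi$, where $\sigma$ has unitary central character and $\chi$ is a positive character of $M$. Casselman's criterion for temperedness [Wa, §III.2] gives $\chi(a)\le1$ for every $a$ in the split center of $M$ that contracts $N$. Some power of $\gamma$ is such an element times a compact element. Hence $\chi(\gamma)\le1$.

Theorem 1.3, applied to the finitely many Levi subgroups up to conjugacy, now bounds the right side. In particular, for every discrete series representation,
$$\frac{|\Theta_\pi(\gamma)|}{\deg(\pi)}\le\frac{C\,|D(\gamma)|^{-1/2}}{\deg(\pi)}.$$
This proves part (1). ∎

### 7.2 Fixed vectors

After an unramified twist, we may assume that $\pi$ has unitary central character. The function $|D|^{-1/2}$ is integrable on $\Lambda$, by (2.1). Theorem 1.3 therefore gives
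$$\dim\pi^{K_n}=\operatorname*{avg}_{\varpi^n\Lambda}\theta_\pi\ll\operatorname*{avg}_{\varpi^n\Lambda}|D|^{-1/2}=q^{nd}\operatorname*{avg}_{\Lambda}|D|^{-1/2}.$$
This proves part (2). ∎

### 7.3 Whittaker functionals on covers

Let $G$ be quasi-split. By the Mœglin–Waldspurger theorem for covers [Pa, Theorem 4.1.2], the dimension of the Whittaker space attached to a regular nilpotent orbit $\mathcal O$ equals $c_{\mathcal O}(\pi)$. In particular, these coefficients are nonnegative.

The regular orbits are exactly the orbits of dimension $2d$. So the local character expansion gives
$$\lim_{n\to\infty}q^{-2nd}\dim\pi^{K_{2n}}=\sum_{\mathcal O\text{ regular}}c_{\mathcal O}(\pi)\,\mu_{\mathcal O}(\Lambda^\perp).$$
Each $\mu_{\mathcal O}(\Lambda^\perp)$ is positive, and the left side is bounded independently of $\pi$ by part (2). This proves part (3). ∎
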